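\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\omax}{\otimes_{\max}}

\begin{document}

\title{Isomorphism and non-isomorphism of reduced hyperbolic group $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for non-cyclic torsion-free hyperbolic groups with the Haagerup property, the von Neumann algebra and the K-theory together form a complete invariant of the reduced $C^\ast$-algebra. We also classify the reduced $C^\ast$-algebras of direct sums of nonabelian free groups: a finite sum remembers the rank of every summand, whereas all countably infinite sums give the same algebra.
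\end{abstract}
\maketitle

\section{Introduction}

The algebras $C^*_r(\F_n)$ were first told apart in 1982, when Pimsner and Voiculescu \cite{PV} computed their K-theory. Cuntz \cite{Cu} gave a second computation, and Gao and Kunnawalkam Elayavalli \cite{GKE} recently read the rank off a space of embeddings into a II$_1$ factor. These algebras are not even elementarily equivalent \cite{KES}. The factors $L(\F_n)$, $2\le n\le\infty$, on the other hand, are all isomorphic \cite{OAI,Sh}. So K-theory is lost on passing to the weak closure. We show that nothing else is lost, and not only for free groups. Let $\cG$ be the class of non-cyclic torsion-free groups which have the Haagerup property and embed in a hyperbolic group. It contains every $\F_n$, $2\le n\le\infty$, and the fundamental groups of closed real and complex hyperbolic manifolds of dimension at least two. Our main result (Corollary \ref{col: main}) is that for $G,H\in\cG$,
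\[
C^*_r(G)\cong C^*_r(H)\iff L(G)\cong L(H)\ \text{ and }\ K_*(C^*_r(G))\cong K_*(C^*_r(H)).
\]
We then extend the non-isomorphism theorem to direct sums of nonabelian free groups and find exactly where it stops (Corollary \ref{col: products}). The algebra $C^*_r(\F_{n_1}\times\dots\times\F_{n_k})$ determines $n_1,\dots,n_k$ up to order, while $C^*_r(\bigoplus_{i=1}^\infty\F_{n_i})$ does not depend on the ranks at all. For instance, $\F_2\times\F_\infty$ and $\F_3\times\F_\infty$ have the same factor and the same K-theory but different reduced $C^*$-algebras, so hyperbolicity cannot be dropped above.

The closest earlier results are the isomorphism theorems for reduced free products of Hirshberg and Phillips \cite{HP}, Shlyakhtenko \cite{Sh}, and Elliott, Li and Niu \cite{ELN}, and Nawata's theorem \cite{Na} that $C^*_r(\F_n)$ forgets $n$ after tensoring with the Razak--Jacelon algebra or with $\mathcal O_2$. All of these use a free product decomposition, whereas we start from an abstract isomorphism of factors. The key point is that the inclusion $C^*_r(G)\subset L(G)$ becomes nuclear when compressed by elements of vanishing $2$-norm (Theorem \ref{thm: small}). Its proof adapts the boundary multipliers of Ozawa \cite{Oz10} and the Cotlar identity and Rosenthal inequality of Mei and Ricard \cite{MR}. It also uses Buchholz's matrix norms \cite{Bu}, a truncation in the spirit of \cite{HM}, and the power trick of \cite{CHH}. We then classify non-nuclear homomorphisms which differ by a nuclear perturbation, following the trace-kernel method of Schafhauser \cite{Sc1,Sc2} and of Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}. The Haagerup property is used only for the universal coefficient theorem (UCT) and for integrality of the trace on $K_0$. We do not treat hyperbolic groups with property (T), where the UCT can fail \cite{Sk}. We also use, and do not reprove, the computation in \cite{PV}.

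\section{Proof of main results}

The symbol $\otimes$ denotes the minimal tensor product. Homomorphisms between unital $C^*$-algebras are unital $*$-homomorphisms unless we say otherwise. We write $Y_\infty=\ell^\infty(Y)/c_0(Y)$, and $\iota\colon Y\to Y_\infty$ for the constant embedding. Let $P=C^*(\F_\infty)$ be the full group $C^*$-algebra. For a completely positive (c.p.) map $\rho\colon X\to E$ put
\[
\hat\rho=\rho\otimes\id\colon X\omax P\to E\omax P,\qquad \fN_X=\ker(X\omax P\to X\otimes P).
\]
We recall three facts about $P$.

\begin{thm}\label{thm: P}\,
\begin{enumerate}
\item (\cite[Corollary 3.8.8]{BO}) If $X$ is unital and exact, a c.p.\ map $\rho\colon X\to E$ is nuclear if and only if $\hat\rho(\fN_X)=0$.
\item (\cite{Ki}) If $M$ is a von Neumann algebra, the norm of $M\omax P$ is the supremum over those representations which are normal on $M$.
\item (\cite{Pi22}) The natural map $\ell^\infty(Y)\omax P\to\ell^\infty(Y\omax P)$ is injective. Hence so is $Y_\infty\omax P\to(Y\omax P)_\infty$.
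\end{enumerate}
\end{thm}

In (1), the cited criterion tests against all $C^*$-algebras. It is enough to test against $P$ because $X$ is exact and every separable unital $C^*$-algebra is a quotient of $P$.

We begin with an estimate on a hyperbolic group $\Lambda$. Fix a finite symmetric generating set, with spheres $S_m$ and Gromov product $(g|h)=\frac12(|g|+|h|-|g^{-1}h|)$. Fix $\delta$ with $(g|k)\ge\min\{(g|h),(h|k)\}-\delta$. For each $r$, the \emph{shadows}
\begin{equation}\label{eq: shadows}
\{k\in\Lambda:(g|k)\ge m-r\},\qquad g\in S_m,
\end{equation}
have multiplicity bounded independently of $m$, since two elements whose shadows meet are at distance at most $2(r+\delta)$.

The chain construction of visual metrics \cite[III.H.3.21]{BH}, applied on $\Lambda$ itself, gives $\alpha>0$ and a symmetric function $\varrho$ which satisfies the triangle inequality and $\frac12e^{-\alpha(g|h)}\le\varrho(g,h)\le e^{-\alpha(g|h)}$. Call $f\colon\Lambda\to\R$ \emph{H\"older} if $|f(g)-f(h)|\le Ce^{-\alpha(g|h)}$ for some $C$. These functions form an algebra. Put $c=\alpha^{-1}\log4$. For $\emptyset\ne Z\subset\Lambda$ and $r\in\R$, a piecewise linear function of $\inf_{z\in Z}\varrho(z,k)$ gives a H\"older function $\chi_{Z,r}\colon\Lambda\to[0,1]$ with
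\[
\chi_{Z,r}(k)=1\ \text{ if }\ \sup_{z\in Z}(z|k)\ge r,\qquad \chi_{Z,r}(k)=0\ \text{ if }\ \sup_{z\in Z}(z|k)\le r-c.
\]

Let $\cM=L(\Lambda)\bar\otimes B(\ell^2)$, with its trace $\Tr$. A \emph{row} is an element $\xi$ of $e_{11}L^2(\cM)$, that is, a square summable function $\Lambda\to\ell^2$. Rows are multiplied by $L(\Lambda)$ on the left and by $\cM$ on the right. As $\xi\xi^*\in L^1(L(\Lambda))$, the norm $\|\xi\|_p$ increases with $p$. Put $(L_f\xi)(k)=f(k)\xi(k)$.

\begin{lem}\label{lem: Cotlar}
Let $p\ge4$ be a power of $2$.
\begin{enumerate}
\item If $f$ is H\"older, then $\|L_f\xi\|_p\le c_p\|f\|_\infty\|\xi\|_p+C\|\xi\|_{p/2}$ for all rows $\xi$. Here $c_p$ depends only on $p$, and $C$ on $p$ and $f$. In particular $L_f$ is bounded for $\|\cdot\|_p$ and, by duality, for $\|\cdot\|_{4/3}$.
\item Let $f_1,\dots,f_n$ be H\"older with $\sum_i|f_i|\le a$. If $\eta_i$ are rows with $L_{f_i}\eta_i=\eta_i$, then
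\[
\Big\|\sum_i\eta_i\eta_i^*\Big\|_p^{1/2}\le c_{p,a}\,n^{1/(2p)}\max_i\|\eta_i\|_{2p}+C\max_i\|\eta_i\|_p.
\]
Here $c_{p,a}$ depends only on $p$ and $a$, and $C$ on $p$ and the $f_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $(R_fx)(w)=f(w^{-1})x(w)$, so that $R_fx=(L_fx^*)^*$. If $\eta=L_f\xi$, a comparison of Fourier coefficients gives
\begin{equation}\label{eq: Cotlar}
\eta\eta^*=L_f(\xi\eta^*)+R_f(\eta\xi^*)-L_fR_f(\xi\xi^*)+\Delta,
\end{equation}
where $\Delta(w)=\sum_k(f(k)-f(w))(f(w^{-1}k)-f(w^{-1}))\langle\xi(k),\xi(w^{-1}k)\rangle$. Since $(k|w)+(w^{-1}k|w^{-1})=|w|$, we have $|\Delta(w)|\le Ce^{-\alpha|w|}\langle\lambda(w)v,v\rangle$ with $v(k)=\|\xi(k)\|$. Rapid decay \cite{dlH} gives $d$ such that $\|x\|_\infty\le C(1+m)^d\|x\|_2$ for $x$ supported on $S_m$. Dually, the $\ell^2$-norm of $w\mapsto\langle\lambda(w)v,v\rangle$ on $S_m$ is at most $C(1+m)^d\|\xi\|_2^2$. Thus
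\[
\|\Delta\|_\infty\le C\sum_me^{-\alpha m}(1+m)^{2d}\|\xi\|_2^2\le C'\|\xi\|_2^2.
\]

For (1) we may assume that $\|f\|_\infty\le1$ and, by density, that $\xi$ is a finite row over $\C[\Lambda]$. For $p=2$ the inequality holds with $c_2=1$ and $C=0$. If it holds for $p$, then it also holds for $R_f$ on $L^p(L(\Lambda))$. So \eqref{eq: Cotlar} and H\"older's inequality give
\[
\|\eta\|_{2p}^2\le2c_p\|\xi\|_{2p}\|\eta\|_{2p}+c_p^2\|\xi\|_{2p}^2+C\|\xi\|_p^2.
\]
Hence it holds for $2p$ with $c_{2p}=3c_p$.

For (2), put $x_i=\eta_i\eta_i^*$ and $x=\sum_ix_i$. By \eqref{eq: Cotlar}, $x_i=(L_{f_i}+R_{f_i}-L_{f_i}R_{f_i})x_i+\Delta_i$. Take independent random signs $\epsilon_i,\epsilon_i'$ and put $f_\epsilon=\sum_i\epsilon_if_i$, so that $\|f_\epsilon\|_\infty\le a$. Then
\[
\sum_iL_{f_i}x_i=\mathbb E\,L_{f_\epsilon}\sum_i\epsilon_ix_i,\qquad \sum_iL_{f_i}R_{f_i}x_i=\mathbb E\,L_{f_\epsilon}R_{f_{\epsilon'}}\sum_i\epsilon_i\epsilon_i'x_i,
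\]
and similarly for the remaining sum. Part (1) and the noncommutative Khintchine inequality \cite{LPP} now give
\[
\|x\|_p\le c'_{p,a}\Big\|\Big(\sum_ix_i^2\Big)^{1/2}\Big\|_p+C\max_i\|\eta_i\|_p^2.
\]
The row $(x_i)$ is the product of the row $(\eta_i)$ and the diagonal matrix $(\eta_i^*)$. Its $p$-norm is therefore at most $\|x\|_p^{1/2}n^{1/(2p)}\max_i\|\eta_i\|_{2p}$. Solving for $\|x\|_p^{1/2}$ proves (2).
\end{proof}

Represent each element of $\Lambda$ by its lexicographically first geodesic word. These normal forms are closed under taking subwords and form a regular language \cite{Ep}. Let $\Sigma(h)$ be the set of $g$ such that the normal form of $g$ followed by that of $h$ is a normal form. By regularity, only finitely many sets $\Sigma(h)$ occur. For a family $b=(b_g)_{g\in S_l}$ in $\cM$, put $T_b\xi=\sum_gg\,\xi\,b_g$. For $0\le j\le l$, consider the matrix with rows indexed by $h\in S_j$ and columns by $g\in S_{l-j}$, whose entry is $b_{gh}$ if $g\in\Sigma(h)$ and $0$ otherwise. Let $\|b\|_\Sigma$ be the largest of the norms of these $l+1$ matrices. If $\|b\|_\Sigma\le1$, the cases $j=0$ and $j=l$ give $\sum b_gb_g^*\le1$ and $\sum b_g^*b_g\le1$. Define
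\[
\gamma_l=\lim_{t\to0}\ \sup\{\|T_b\xi\|_2:\|b\|_\Sigma\le1,\ \|\xi\|_2\le1,\ \|\xi\|_1\le t\}\le|S_l|.
\]

\begin{lem}\label{lem: subexp}
We have $\limsup_l\gamma_l^{1/l}\le1$.
\end{lem}

\begin{proof}
Fix a power of two $p\ge4$, an integer $l$, and $0<\epsilon<1$. Put
\[
n=\max_{m\le l}|S_m|,\qquad\gamma=\max_{m\le l}\gamma_m,\qquad\beta=\epsilon^{-1}n^{1/(2p)}+\epsilon^{1/3}\gamma\ge1.
\]
The letter $C$ stands for constants depending only on $p$, $\Lambda$ and the generating set. We will show that
\begin{equation}\label{eq: bootstrap}
\gamma_l\le C(l+1)^{3/2}\beta.
\end{equation}
This suffices. The right side increases with $l$, so it also bounds $\gamma$. Choosing $\epsilon$ with $C(l+1)^{3/2}\epsilon^{1/3}=\frac12$ gives $\gamma\le C'(l+1)^6n^{1/(2p)}$. Now $n$ grows at most exponentially in $l$, and $p$ is arbitrary.

We first sort the terms of $T_b\xi$ by the amount of cancellation. Put $\chi_h=\chi_{\{h^{-1}\},|h|-\delta}$. For $h\in S_j$ with $j\le l$, let $h_i$ be its suffix of length $i$, and put
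\[
\varphi_h=\chi_{h_0}\cdots\chi_{h_{j-1}}(1-\chi_h),
\]
omitting the last factor if $j=l$. For each element of $S_l$, the functions $\varphi_h$ of its suffixes sum to $1$. Suppose $\varphi_h(k)\ne0$, and let $r=1+\delta+c$. Then $(h^{-1}|k)\ge j-r$. If $j<l$, then also $(h^{-1}|k)<j-\delta$. For $g\in\Sigma(h)$ we have $((gh)^{-1}|h^{-1})=j$, so hyperbolicity forces $((gh)^{-1}|k)<j$. Therefore
\begin{equation}\label{eq: no cancel}
(g^{-1}|hk)=((gh)^{-1}|k)-(h^{-1}|k)\le r\qquad(g\in\Sigma(h)).
\end{equation}

Let $\|b\|_\Sigma\le1$ and $\|\xi\|_2\le1$. Fix $j$ and one of the sets $\Sigma=\Sigma(h)$, and put $m=l-j$. With $h$ ranging over the elements of $S_j$ with $\Sigma(h)=\Sigma$, let $\Xi$ be the concatenation of the rows $hL_{\varphi_h}\xi$. For $g\in S_m\cap\Sigma$ let $B_g$ be the column $(b_{gh})_h$, and put $B_g=0$ for the other $g\in S_m$. We identify finite sums of copies of $\ell^2$ with $\ell^2$. Then $T_b\xi$ is the sum, over all $j$ and $\Sigma$, of the rows $T_B\Xi$. The matrices defining $\|B\|_\Sigma$ are, up to zero rows, submatrices of those defining $\|b\|_\Sigma$. So $\|B\|_\Sigma\le1$. By \eqref{eq: shadows}, $\|\Xi\|_2\le C$. By Lemma \ref{lem: Cotlar}(1), $\|\Xi\|_1$ is bounded by a multiple, depending on $l$, of $\|\xi\|_{4/3}\le\|\xi\|_1^{1/2}$.

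If $j=l$, then $\|T_B\Xi\|_2\le C$. If $j<l$, put $f=1-\chi_{\Sigma^{-1},r+c}$. Only finitely many functions $f$ arise in this way, independently of $l$, and $L_f\Xi=\Xi$ by \eqref{eq: no cancel}. Thus \eqref{eq: bootstrap} follows once we show that $T=T_BL_f$ satisfies
\begin{equation}\label{eq: T}
\|T\Xi\|_2\le C(l+1)^{1/2}\beta
\end{equation}
for \emph{every} row with $\|\Xi\|_2\le1$ and $\|\Xi\|_1$ small enough, uniformly in $B$.

Consider first a row $\Xi$ with $\|\Xi\|_\infty\le1$ whose left support has trace $d$. We claim that
\begin{equation}\label{eq: flat}
\|T\Xi\|_2\le C\beta d^{1/2}
\end{equation}
once $d$ is below a threshold independent of $\Xi$ and $B$. Put $\eta=L_f\Xi$. Then $\|\eta\|_s\le Cd^{1/s}$ for $s=\frac43,2,p,2p$. Let $q\in\cM$ be the spectral projection of $|\eta|$ for $(\epsilon,\infty)$. We have
\[
\Tr(q)\le C\epsilon^{-2}d,\qquad\|\eta(1-q)\|_2\le C\epsilon^{1/3}d^{1/2},\qquad\|\eta(1-q)\|_1\le Cd^{3/4}.
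\]
By the definition of $\gamma_m$, it follows that $\|T_B(\eta(1-q))\|_2\le C\epsilon^{1/3}(\gamma+1)d^{1/2}$ for small $d$.

The remaining part $T_B(\eta q)$ is the product of the row $(g\eta)_g$ and the column $(qB_g)_g$, where $g\in S_m\cap\Sigma$. Since $(g|gk)=m-(g^{-1}|k)$, the function $\chi_{\{g\},m-r-c}$ equals $1$ on the support of $g\eta$. These functions have sum at most $C$ by \eqref{eq: shadows}. So Lemma \ref{lem: Cotlar}(2) gives $\|(g\eta)_g\|_{2p}\le C(nd)^{1/(2p)}$ for small $d$. The column is a contraction, and its squared $2$-norm is $\sum\Tr(qB_gB_g^*)\le\Tr(q)$. For $\frac1s=\frac12-\frac1{2p}$ its $s$-norm is thus at most $C\epsilon^{-1}d^{1/s}$. H\"older's inequality completes the proof of \eqref{eq: flat}.

Now let $\|\Xi\|_2\le1$. Write $\Xi=\sum_{i\in\Z}\Xi_i$, where $\Xi_i$ is the part of $\Xi$ with singular values in $(2^{i-1},2^i]$, and put $a_i=\|\Xi_i\|_2$. Choose $i_0$ so large that \eqref{eq: flat} applies to $2^{-i}\Xi_i$ for all $i>i_0$. Then $\|T\Xi_i\|_2\le C\beta a_i$ for these $i$. The part $\sum_{i\le i_0}\Xi_i$ has squared $2$-norm at most $2^{i_0}\|\Xi\|_1$, so it may be discarded. As $T$ has norm at most $Cn$ for $\|\cdot\|_4$ and for $\|\cdot\|_{4/3}$,
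\[
|\langle T\Xi_i,T\Xi_k\rangle|\le Cn^2\|\Xi_i\|_4\|\Xi_k\|_{4/3}\le Cn^22^{(i-k)/2}a_i^{1/2}a_k^{3/2}.
\]
Since $\sum a_i^2\le1$, the pairs with $|k-i|\ge N$ contribute at most $Cn^22^{-N/2}$ to $\|T\Xi\|_2^2$. The other pairs contribute at most $CN\beta^2$. Taking $N$ to be a large multiple of $l+1$ gives \eqref{eq: T}.
\end{proof}

\begin{thm}\label{thm: small}
Let $G$ be a subgroup of a hyperbolic group and $z\in\fN_{C^*_r(G)}$. If $(x_n)$ is a bounded sequence in $L(G)$ with $\|x_n\|_2\to0$, then $z(x_n\otimes1)\to0$ in $L(G)\omax P$.
\end{thm}

\begin{proof}
Let $G\subset\Lambda$ with $\Lambda$ hyperbolic, and suppose that the conclusion fails. Every separable normal $L(G)$-module is a summand of $\ell^2(G)\otimes\ell^2$, and on the complement we may let $P$ act by a character. So, by Theorem \ref{thm: P}(2) and after passing to a subsequence, there are representations of $P$ on rows by right multiplication, one for each $n$, and unit rows $\zeta_n$ with $\inf_n\|zx_n\zeta_n\|_2>0$. Note that $\|x_n\zeta_n\|_1\le\|x_n\|_2\to0$.

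In a Hilbert space ultrapower of the space of rows, the sequences $(\xi_n)$ with $\|\xi_n\|_1\to0$ along the ultrafilter form a closed invariant subspace. It carries a representation $\pi$ of $C^*_r(G)\omax P$ with $\pi(z)\ne0$.

Let $w\in\C[G]\odot P$ be supported in the ball of radius $R$. In the $n$-th representation it acts as $\xi\mapsto\sum g\xi b_g$ for some $b_g\in\cM$. For a set $\Sigma$ as above, take the matrix $(b_{gh})$ with $h\in S_j$, $\Sigma(h)=\Sigma$ and $g\in S_{l-j}\cap\Sigma$. Right multiplication by this matrix is a corner of the operator given by $w$ on $\ell^2(\Lambda)\otimes e_{11}L^2(\cM)$, namely the corner from the vectors $\delta_{h^{-1}}$ to the vectors $\delta_g$. Hence $\|(b_g)_{g\in S_l}\|_\Sigma\le C\|w\|_{\min}$, where $C$ is the number of sets $\Sigma$. It follows that $\|\pi(w)\|\le C\sum_{l\le R}\gamma_l\,\|w\|_{\min}$. Apply this to $(w^*w)^k$, take $2k$-th roots, and use Lemma \ref{lem: subexp}. We get $\|\pi(w)\|\le\|w\|_{\min}$, which contradicts $\pi(z)\ne0$.
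\end{proof}

We turn to the classification of nuclear perturbations.

\begin{defn}
A $C^*$-algebra $X$ is \emph{admissible} if it is unital, separable, exact, simple and infinite-dimensional, satisfies the UCT, and has a unique tracial state $\tau$, with strict comparison with respect to $\tau$ and $\tau(K_0(X))=\Z$. We write $M_X$ for the II$_1$ factor $\pi_\tau(X)''$.
\end{defn}

If $G\in\cG$, then $C^*_r(G)$ is admissible. Simplicity, uniqueness of the trace and strict comparison follow from \cite{Oz25,Ro25}, which extend \cite{AGKEP}, because $G$ is torsion-free and acylindrically hyperbolic. For exactness see \cite[Section 5.3]{BO}. The UCT is in \cite{Tu}, and integrality of the trace is a consequence of the Baum--Connes conjecture \cite{HK}.

From now on $X$ and $Y$ are admissible, and $J\subset Y_\infty$ is the ideal of sequences with $\|y_n\|_2\to0$. We use two standard consequences of the diagonal argument. First, a countable system of $*$-polynomial equations in bounded variables over $Y_\infty$ is solvable if each finite part is approximately solvable. Second, for each separable $C^*$-subalgebra $E\subset Y_\infty$, some positive contraction in $J\cap E'$ acts as a unit on $E\cap J$. By Kaplansky's theorem, $Y_\infty/J$ is the quotient of $\ell^\infty(M_Y)$ by the $2$-norm null sequences. As the trace of $X$ is unique, a homomorphism $X\to Y_\infty/J$ extends uniquely to a $2$-norm isometric homomorphism on $M_X$.

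\begin{defn}
For unital c.p.\ maps $\phi,\psi\colon X\to Y_\infty$, write $\phi\sim\psi$ if they agree modulo $J$ and $\hat\phi=\hat\psi$ on $\fN_X$. Write $\phi\approx\psi$ if $\Ad(u)\phi\sim\psi$ for some unitary $u\in Y_\infty$. Maps into $Y$ are compared after composing with $\iota$. We call $X$ and $Y$ \emph{nuclearly equivalent} if there are homomorphisms $\Phi\colon X\to Y$ and $\Psi\colon Y\to X$ with $\Psi\Phi\approx\id_X$ and $\Phi\Psi\approx\id_Y$.
\end{defn}

Both relations are equivalence relations, and both are preserved by composition on either side with homomorphisms between admissible algebras. If $N$ is nuclear, then $\fN_{X\otimes N}=\fN_X\otimes N$. So nuclear equivalence is preserved by tensoring with an admissible nuclear algebra.

For a nonseparable algebra $E$, we let $KK^i(\,\cdot\,,E)$ be the inductive limit over the separable subalgebras of $E$. Fix a separable commutative $C^*$-algebra $Q$. Let $\Gamma(X)$ and $\Gamma(Y_\infty)$ be the groups obtained by applying $KK(Q,\,\cdot\,)$ to the mapping cones of $X\to M_X$ and of $Y_\infty\to Y_\infty/J$. Excision gives $\Gamma(Y_\infty)=KK(Q,J)$. A homomorphism $\phi$ from $X$ to $Y$ or to $Y_\infty$ induces a map $\phi_\#$ on these groups, and so does a homomorphism of sequence algebras which respects the ideals $J$. These maps are functorial, and inner automorphisms of $Y_\infty$ act trivially. For $s\in\Gamma(X)$, let $\bar s$ be its image in $KK(Q,X)$.

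Suppose that the homomorphisms $\phi,\psi\colon X\to Y_\infty$ agree modulo $J$. They define a class $[\phi,\psi]\in KK(X,J)$. The two induced maps of cones differ by $(x,f)\mapsto\phi(x)-\psi(x)\in J$, so
\begin{equation}\label{eq: difference}
\phi_\#s-\psi_\#s=[\phi,\psi]\circ\bar s.
\end{equation}

We call $s\in\Gamma(X)$ a \emph{marking} if $\bar s$, together with the unit of $X$, is a KK-equivalence from $\C\oplus Q$ to $X$. Since $K_*(M_X)=(\R,0)$, the UCT gives $KK(Q,M_X)=\operatorname{Hom}(K_0(Q),\R)$. Thus a class in $KK(Q,X)$ lifts to $\Gamma(X)$ exactly when it maps $K_0(Q)$ into $\ker\tau$. As $K_0(X)=\Z[1]\oplus\ker\tau$, a marking exists whenever $K_0(Q)\cong\ker\tau$ and $K_1(Q)\cong K_1(X)$, and there is always such a $Q$. Since $\Z$ cancels from direct sums of abelian groups, admissible algebras with isomorphic K-groups have markings over the same $Q$.

Hilbert modules below are countably generated over a separable $C^*$-algebra $D$. A c.p.\ map $\beta\colon X\to\mathcal L(\cF)$ is \emph{weakly nuclear} if all the maps $\langle\xi,\beta(\cdot)\xi\rangle$ are nuclear. By Theorem \ref{thm: P}(1), it is enough to check this on generators of $\cF$. It implies that the maps $(\langle\xi_i,\beta(\cdot)\xi_j\rangle)_{i,j\le k}$, and the maps $T^*\beta(\cdot)T$ for compact $T$, are nuclear. A \emph{representation} will mean a weakly nuclear, possibly non-unital, $*$-homomorphism. A \emph{pair} consists of two representations with compact differences.

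\begin{lem}\label{lem: KK}\,
\begin{enumerate}
\item Every $\kappa\in KK(X,D)$ with $\kappa_*[1]=0$ is the class of a pair of unital representations.
\item Let $(\alpha,\alpha')$ be a pair of unital representations on $\cE$ with class $0$. There are a unital representation $\beta$ on some $\cF$ and unitaries $u_n\in1+\K(\cE\oplus\cF)$ with $\Ad(u_n)(\alpha\oplus\beta)\to\alpha'\oplus\beta$ pointwise in norm.
\item Let $\theta\colon X\to\mathcal L(\cE)$ be unital, c.p., weakly nuclear and multiplicative modulo compacts, with class $0$ in $KK^1(X,D)$. There are unital representations $\alpha,\beta$ such that $\alpha-\theta\oplus\beta$ has compact values.
\end{enumerate}
\end{lem}

\begin{proof}
As $X$ is KK-equivalent to a nuclear algebra, $KK^i_{\rm nuc}(X,D)=KK^i(X,D)$ \cite{Sk}. For possibly non-unital representations, the three statements are then known. They are, in order, the Cuntz picture of $KK_{\rm nuc}$ (valid for every $\kappa$), the stable uniqueness theorem of Dadarlat and Eilers \cite{DE}, and the identification of $\operatorname{Ext}_{\rm nuc}$ with $KK^1_{\rm nuc}$. See Section 2 of \cite{Sc2} and of \cite{Sc1}. We only have to arrange unitality.

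In (2), the unitaries asymptotically commute with the image of $1$. We compress by this projection and take polar parts.

In (1), represent $\kappa$ by $(\alpha,\alpha')$. The pair of projections $(\alpha(1),\alpha'(1))$ has class $0$. By stable uniqueness for $\C$, they become conjugate by a unitary in $1+\K$ after adding a projection to both. By Kasparov's stabilization theorem we may assume that the range of this projection is $\ell^2\otimes D$. It is then the image of $1$ under a scalar representation of $X$. Add this representation to $\alpha$ and $\alpha'$, conjugate, and cut down by the common image of $1$.

In (3), the pair $(\alpha(1),1\oplus\beta(1))$ has some class $k\in K_0(D)$. Since $\C\to X$ is split injective in KK-theory, there is a pair $(\alpha',\beta')$ whose class sends $[1]$ to $-k$. Add it to $(\alpha,\beta)$ and argue as in (1).
\end{proof}

The next lemma places the representations $\beta$ inside $J$. The combination of excision and strict comparison in its proof comes from Matui and Sato \cite{MS}.

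\begin{lem}\label{lem: embedding}
Let $\theta\colon X\to Y_\infty$ be unital, c.p.\ and multiplicative modulo $J$. Let $D\subset J$ be a separable $C^*$-subalgebra, and $\beta$ a unital representation on a Hilbert $D$-module $\cF$. There is a linear map $V\colon\cF\to J$ such that, for all $a\in X$, $d\in D$ and $\xi,\zeta\in\cF$,
\[
V(\xi)^*V(\zeta)=\langle\xi,\zeta\rangle,\qquad V(\beta(a)\xi d)=\theta(a)V(\xi)d,\qquad dV(\xi)=0.
\]
\end{lem}

\begin{proof}
Fix a pure state $\omega$ on $X$ and a positive contraction $e\in J$ acting as a unit on $D$. We claim that for every separable $C^*$-algebra $E\subset Y_\infty$ containing $\theta(X)$, there is $v\in J$ with
\begin{equation}\label{eq: v}
(E\cap J)v=0,\qquad v^*\theta(a)v=\omega(a)e\quad(a\in X).
\end{equation}
It is enough to achieve this approximately on a finite subset of $X$. Note that $\theta$ acts multiplicatively on the $\theta(X)$-invariant right ideal $\{x:(E\cap J)x=0\}$.

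By excision \cite[Section 1.4]{BO} and functional calculus, there are positive contractions $f,f'\in X$ with $ff'=f'\ne0$ and $faf$ close to $\omega(a)f^2$ on the finite set. Choose a positive contraction $h\in J\cap E'$ acting as a unit on $E\cap J$. Then $y=(1-h)\theta(f')$ is positive, $\theta(f)y=y$, and $(E\cap J)y=0$. Lift $y$ and $e$ to positive contractions $y_n$ and $e_n$. Replacing $e_n$ by $(e_n-\tau(e_n)^{1/2})_+$, we may assume that $d_\tau(e_n)\to0$. With $t=\tau(f')/2>0$, we have $\liminf d_\tau((y_n-t)_+)\ge t$. For large $n$, strict comparison gives $v_n\in\overline{(y_n-t)_+Y}$ with $v_n^*v_n=(e_n-\frac1n)_+$. Then $v=(v_n)$ satisfies $v^*v=e$ and $\min(y/t,1)v=v$. Hence $(E\cap J)v=0$ and $\theta(f)v=v$. So $v^*\theta(a)v=v^*\theta(faf)v$ is close to $\omega(a)e$, proving the claim.

Let $E=C^*(\theta(X),D)$. Applying the claim repeatedly to larger algebras, we find $v_1,v_2,\ldots\in J$ with $(E\cap J)v_l=0$ and $v_l^*\theta(a)v_{l'}=\delta_{ll'}\omega(a)e$. Let $(\xi_i)$ be dense in $\cF$, and fix $k$. The map $(\langle\xi_i,\beta(\cdot)\xi_j\rangle)_{i,j\le k}$ is approximated by compositions $\mu\nu$, with $\nu\colon X\to M_r$ unital c.p.\ and $\mu\colon M_r\to M_k(D)$ c.p. The GNS representation of $\omega$ is faithful and its image contains no nonzero compact operator. By the matrix form of Glimm's lemma, $\nu$ is thus approximated by maps $a\mapsto(\omega(b_s^*ab_t))_{s,t}$ with $b_s\in X$. Factoring the Choi matrix of $\mu$, write $\mu(e_{st})_{ij}=\sum_lc_{lsi}^*c_{ltj}$ with $c_{lsi}\in D$. The elements $x_i=\sum_{l,s}\theta(b_s)v_lc_{lsi}$ then satisfy
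\[
(E\cap J)x_i=0,\qquad x_i^*\theta(a)x_j=\sum_{s,t}\omega(b_s^*ab_t)\mu(e_{st})_{ij}.
\]
By the diagonal argument there are $x_1,x_2,\ldots$ with $(E\cap J)x_i=0$ and $x_i^*\theta(a)x_j=\langle\xi_i,\beta(a)\xi_j\rangle$ for all $i$, $j$ and $a$. They lie in $J$ because $x_i^*x_i\in D$. A finite sum $\sum\theta(a_i)x_id_i$ has the same norm as $\sum\beta(a_i)\xi_id_i$. So $\xi_i\mapsto x_i$ extends to the required map.
\end{proof}

We shall use the lemma as follows. Let $I\subset D$ be a $C^*$-subalgebra with $\theta(X)I\subset I$. Then $\theta$ acts by left multiplication on the Hilbert $D$-module $\cE=\overline{ID}$, and $I\subset\K(\cE)$. The map $(x,\xi)\mapsto x+V\xi$ from $\cE\oplus\cF$ to $J$ preserves inner products. It induces an embedding $j\colon\K(\cE\oplus\cF)\to J$ with
\begin{equation}\label{eq: j}
j|_I=\id,\qquad\theta(a)j(T)=j\big((\theta\oplus\beta)(a)T\big).
\end{equation}
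Suppose also that $\hat\theta(\fN_X)(I\otimes1)=0$. Then the maps $x^*\theta(\cdot)x$, $x\in I$, are nuclear into $J$, and hence into every sufficiently large separable $D$. For such $D$, the action of $\theta$ on $\cE$ is weakly nuclear.

\begin{thm}\label{thm: perturb}
Let $s\in\Gamma(X)$ be a marking.
\begin{enumerate}
\item Let $\theta\colon X\to Y_\infty$ be unital, c.p.\ and multiplicative modulo $J$, with $\hat\theta$ multiplicative on $\fN_X$. Then there is a homomorphism $\phi\sim\theta$.
\item For every homomorphism $\theta\colon X\to Y_\infty$ and every $t\in\Gamma(Y_\infty)$, there is a homomorphism $\phi\sim\theta$ with $\phi_\#s=t$.
\item Homomorphisms $\phi,\psi\colon X\to Y_\infty$ with $\phi\approx\psi$ and $\phi_\#s=\psi_\#s$ are unitarily equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $I$ be the ideal of $C^*(\theta(X))$ generated by the elements $\theta(ab)-\theta(a)\theta(b)$. The ideal $\fN_X$ lies in the multiplicative domain of $\hat\theta$, so $\hat\theta(\fN_X)(I\otimes1)=0$. The extension $0\to I\to C^*(\theta(X))\to X\to0$ has a class in $KK^1(X,I)$. Its image in $KK^1(X,J)$ is the boundary of the class of $X\to Y_\infty/J$. This homomorphism factors through $M_X$. The class of $X\to M_X$ is determined by the trace on $K_0(X)$, so it factors through the unit $\C\to M_X$. As the unit lifts to $Y_\infty$, the boundary vanishes.

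For $D$ large, Lemma \ref{lem: KK}(3) therefore applies to the action of $\theta$ on $\cE=\overline{ID}$. With the resulting $\alpha,\beta$, and with $j$ as in \eqref{eq: j}, put
\begin{equation}\label{eq: phi}
\phi(a)=\theta(a)+j\big(\alpha(a)-(\theta\oplus\beta)(a)\big).
\end{equation}
Write $\theta'=\theta\oplus\beta$. By \eqref{eq: j},
\[
\phi(a)\phi(b)-\phi(ab)=\theta(a)\theta(b)-\theta(ab)+j\big(\theta'(ab)-\theta'(a)\theta'(b)\big)=0.
\]
So $\phi$ is a homomorphism, and $\phi(a)j(T)=j(\alpha(a)T)$. Let $I'$ be the range of $j$, and let $z\in\fN_X$ be positive. Since $\alpha$ and $\theta'$ are weakly nuclear, both $\hat\phi(z)$ and $\hat\theta(z)$ annihilate $I'\otimes1$. Their difference lies in the closure of $I'\odot P$, so it is $0$. Thus $\phi\sim\theta$.

(2) As $s$ is a marking, there is $\kappa\in KK(X,J)$ with $\kappa_*[1]=0$ and $\kappa\circ\bar s=t-\theta_\#s$. By Lemma \ref{lem: KK}(1), it comes from a unital pair $(\alpha,\beta)$ on a module $\cF$ over some separable $D\subset J$. Define $\phi$ by \eqref{eq: phi}, with $I=0$. As before, $\phi$ is a homomorphism and $\phi\sim\theta$. The maps $j$, $V$ and $D\subset J$ combine to a $*$-homomorphism from the linking algebra $\K(\cF\oplus D)$ to $M_2(J)$. It follows that $[\phi,\theta]=\kappa$. Now use \eqref{eq: difference}.

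(3) We may assume that $\phi\sim\psi$. Let $I$ be the ideal of $C^*(\phi(X),\psi(X))$ generated by the elements $\phi(a)-\psi(a)$. For $z\in\fN_X$ and $a\in X$,
\[
\hat\phi(z)(\phi(a)\otimes1)=\hat\phi(z(a\otimes1))=\hat\psi(z(a\otimes1))=\hat\phi(z)(\psi(a)\otimes1).
\]
So $\hat\phi(\fN_X)=\hat\psi(\fN_X)$ annihilates $I\otimes1$. By \eqref{eq: difference} and unitality, $[\phi,\psi]=0$ in $KK(X,J)$. For $D$ large, $\phi$ and $\psi$ thus act on $\cE=\overline{ID}$ as a pair with class $0$. Take $\beta$ and $u_n$ from Lemma \ref{lem: KK}(2), and take $j$ as in \eqref{eq: j} for $\theta=\phi$. The unitaries $w_n=1+j(u_n-1)$ satisfy
\[
w_n\phi(a)w_n^*-\psi(a)=j\big(u_n(\phi\oplus\beta)(a)u_n^*-(\psi\oplus\beta)(a)\big)\to0.
\]
The diagonal argument gives an exact unitary equivalence.
\end{proof}

A map $r\colon\mathbb N\to\mathbb N$ with $r(n)\to\infty$ induces an endomorphism $r^*$ of $Y_\infty$. We recall from \cite[Theorem 4.3]{Ga} that if a homomorphism $\phi\colon X\to Y_\infty$ is unitarily equivalent to $r^*\phi$ for all such $r$, then it is unitarily equivalent to $\iota\Phi$ for some homomorphism $\Phi\colon X\to Y$.

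\begin{col}\label{col: iso}
Let $s\in\Gamma(X)$ be a marking and let $t\in\Gamma(Y)$.
\begin{enumerate}
\item If $\theta\colon X\to Y_\infty$ is a homomorphism with $r^*\theta\approx\theta$ for all $r$, then there is a homomorphism $\Phi\colon X\to Y$ with $\iota\Phi\approx\theta$ and $(\iota\Phi)_\#s=\iota_\#t$.
\item If $X$ and $Y$ are nuclearly equivalent and $t$ is a marking, then there is an isomorphism $\Theta\colon X\to Y$ with $(\iota\Theta)_\#s=\iota_\#t$.
\end{enumerate}
\end{col}

\begin{proof}
(1) Choose $\phi\sim\theta$ with $\phi_\#s=\iota_\#t$. Then $r^*\phi\approx\phi$, and $(r^*\phi)_\#s=\phi_\#s$ because $r^*\iota=\iota$. Apply Theorem \ref{thm: perturb}(3) and the result just recalled.

(2) By (1), we can choose the maps $\Phi,\Psi$ of a nuclear equivalence so that $(\iota\Phi)_\#s=\iota_\#t$ and $(\iota\Psi)_\#t=\iota_\#s$. Let $\Psi_\infty\colon Y_\infty\to X_\infty$ be induced by $\Psi$. Then
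\[
(\iota\Psi\Phi)_\#s=(\Psi_\infty)_\#\iota_\#t=(\iota\Psi)_\#t=\iota_\#s.
\]
By Theorem \ref{thm: perturb}(3), $\Psi\Phi$ is approximately inner, and likewise so is $\Phi\Psi$. Elliott's intertwining argument gives an isomorphism which is approximately unitarily equivalent to $\Phi$.
\end{proof}

We can now bring in Theorem \ref{thm: small}.

\begin{thm}\label{thm: link}
If $G,H\in\cG$ and $L(G)\cong L(H)$, then $C^*_r(G)$ and $C^*_r(H)$ are nuclearly equivalent.
\end{thm}

\begin{proof}
Regard $A=C^*_r(G)$ and $B=C^*_r(H)$ as weakly dense subalgebras of one factor $M$. By weak amenability \cite{Oz08}, there are finitely supported multipliers $m_n\colon M\to B$, with bounded cb-norms, which converge pointwise to the identity in norm on $B$ and in $2$-norm on $M$. A cluster point $M\to B^{**}$ of these maps extends to a completely bounded projection $M^{**}\to B^{**}$. A von Neumann subalgebra which is the range of a completely bounded projection is the range of a conditional expectation \cite{CS,Pi95}. So there is a unital c.p.\ map $\Theta\colon M\to B^{**}$ which is the identity on $B$. We replace its component in the direct summand $M$ of $B^{**}$ by $\id_M$. By \cite[Proposition 3.6.6]{BO} we have $B\omax P\subset M\omax P$, and the same holds for $A$.

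We claim that $\fN_A=\fN_B$ inside $M\omax P$. By Theorem \ref{thm: small} and Kaplansky's theorem, both are ideals of $M\omax P$. If $\fN_A\not\subset\fN_B$, there is a nonzero representation $\pi$ of $M\omax P$ on a Hilbert space which kills $\fN_B$ and is nondegenerate on $\fN_A$. It is normal on $M$ by Theorem \ref{thm: small}. So, for $w\in M\odot P$,
\[
\|\pi(w)\|\le\liminf_n\|\pi((m_n\otimes\id)w)\|\le\sup_n\|m_n\|_{\rm cb}\,\|w\|_{\min}.
\]
Thus $\pi$ kills $\fN_A$, a contradiction. The claim follows by symmetry. We write $\fN$ for this common ideal.

Choose a separable $C^*$-algebra $E\subset M$ containing $A$ and $B$ for which $E\omax P\to M\omax P$ is injective. Let $F\subset E$ be a finite-dimensional subspace, and let $k\ge1$. By the principle of local reflexivity for Banach spaces, $\id\otimes\Theta|_F$ is a point-weak$^*$ limit of contractions $M_k(F)\to M_k(B)$. Averaging on both sides over a finite group of unitaries which spans $M_k$, we may take these contractions to be of the form $\id\otimes T$. After passing to convex combinations, the maps $T$ converge to the identity in norm on $F\cap B$ and in $2$-norm on $F$. Letting $F$ and $k$ grow, we get a complete contraction $\theta\colon E\to B_\infty$ which equals $\iota$ on $B$ and agrees modulo $J$ with the constant embedding of $E\subset M$. It is unital, hence c.p. Moreover $\hat\theta=\hat\iota$ on $\fN\subset B\omax P$.

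By Theorem \ref{thm: perturb}(1), there is a homomorphism $\phi\sim\theta|_A$. The description of $\theta$ shows that $r^*\phi\sim\phi$ for all $r$. By Corollary \ref{col: iso}(1), there are $\Phi\colon A\to B$ and unitary conjugates $\Phi_n$ of $\Phi$ with
\[
\|\Phi_n(a)-a\|_2\to0\quad(a\in A),\qquad\|\hat\Phi_n(z)-z\|\to0\quad(z\in\fN).
\]
In the same way we obtain $\Psi,\Psi_n\colon B\to A$. All these maps extend to $2$-norm isometries of $M$, so the compositions $\Psi_n\Phi_n$ have the same two properties. They are unitary conjugates of $\Psi\Phi$. Hence $\Psi\Phi\approx\id_A$, by Theorem \ref{thm: P}(3). Similarly $\Phi\Psi\approx\id_B$.
\end{proof}

\begin{col}\label{col: main}
Let $G,H\in\cG$. Then $C^*_r(G)\cong C^*_r(H)$ if and only if $L(G)\cong L(H)$ and $K_i(C^*_r(G))\cong K_i(C^*_r(H))$ for $i=0,1$.
\end{col}

\begin{proof}
The conditions are necessary because the traces are unique. They are sufficient by Theorem \ref{thm: link} and Corollary \ref{col: iso}(2), as the two algebras have markings over the same $Q$.
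\end{proof}

It remains to treat direct sums. Write $A_n=C^*_r(\F_n)$ for $2\le n\le\infty$. Then $K_0(A_n)=\Z[1]$, and the generators of $\F_n$ give a basis of $K_1(A_n)$ \cite{PV}. By \cite{El}, there is a nuclear admissible algebra $N_1$ which absorbs the Jiang--Su algebra $\mathcal Z$ and has $K_0(N_1)=\Z[1]$ and $K_1(N_1)=\Z$. Put $N=N_1^{\otimes\infty}$. The algebras $A_n\otimes N_1$ and $A_n\otimes N$ are admissible. Indeed, strict comparison follows from $\mathcal Z$-stability \cite{Ror}, and the K-groups are given by the K\"unneth formula, in which the trace vanishes on products of two odd classes.

\begin{lem}\label{lem: absorb}
If $E=\bigotimes_{i=1}^\infty A_{n_i}$, then $E\cong E\otimes N$.
\end{lem}

\begin{proof}
Fix $n$. There are homomorphisms $N_1\to\mathcal Z$ \cite{CGSTW} and $\mathcal Z\to A_\infty\subset A_n$ \cite[Section 6.3]{Ro12}; here $A_\infty$ means $C^*_r(\F_\infty)$. Over $Q_1=C_0(\R)$, take a marking $s$ of $N_1$ and an element $t\in\Gamma(A_n)$ which lifts the $K_1$-class of the first generator. Corollary \ref{col: iso}(1) gives $\mu\colon N_1\to A_n$ with $(\iota\mu)_\#s=\iota_\#t$.

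Let $a$ and $b$ be the inclusions of $A_n$ and $N_1$ into $X=A_n\otimes N_1$. The elements $a_\#t$ and $b_\#s$ lift two members of a basis of $K_1(X)$. They are therefore the first two components of a marking of $X$ over some $Q_1\oplus Q_1\oplus Q'$. Exchanging these components gives another marking. By Corollary \ref{col: iso}(2), there is an automorphism $\Theta$ of $X$ with
\[
(\iota\Theta b)_\#s=(\iota a)_\#t=(\iota a\mu)_\#s.
\]
Now $\fN_{N_1}=0$, and $M_{N_1}$ is hyperfinite by Connes' theorem. Any two embeddings of $M_{N_1}$ into $M_X$ are thus approximately unitarily equivalent in $2$-norm, and so $\Theta b\approx a\mu$. By Theorem \ref{thm: perturb}(3), these two maps are approximately unitarily equivalent in norm. So an automorphism of $A_n\otimes N_1$ can move any given finite subset of $1\otimes N_1$ arbitrarily close to $A_n\otimes1$.

Apply this to $A_{n_i}\otimes N_1\subset E\otimes N_1$ for large $i$. We obtain automorphisms of $E\otimes N_1$ which almost fix a given finite subset of $E$, and move a given element of $E\otimes N_1$ arbitrarily close to $E$. By the intertwining criterion \cite[Proposition 1.2]{Sh}, the existence of such automorphisms implies $E\cong E\otimes N_1$. Finally, split the index set into infinitely many infinite subsets and apply this to each of them.
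\end{proof}

\begin{col}\label{col: products}
Let $(n_i)_{i\in I}$ and $(m_j)_{j\in I'}$ be nonempty countable families in $\{2,3,\dots,\infty\}$. Then
\[
C^*_r\Big(\bigoplus_{i\in I}\F_{n_i}\Big)\cong C^*_r\Big(\bigoplus_{j\in I'}\F_{m_j}\Big)
\]
if and only if either both families are infinite, or both are finite and they agree up to order.
\end{col}

\begin{proof}
Since $L(\F_n)\cong L(\F_2)$ \cite{OAI,Sh}, Theorem \ref{thm: link} shows that $A_n\otimes N$ and $A_2\otimes N$ are nuclearly equivalent. All their K-groups are free of countably infinite rank, so they are isomorphic by Corollary \ref{col: iso}(2). If $I$ is infinite, then Lemma \ref{lem: absorb} and $N\cong N^{\otimes\infty}$ give
\[
\bigotimes_{i\in I}A_{n_i}\cong\bigotimes_{i\in I}(A_{n_i}\otimes N)\cong(A_2\otimes N)^{\otimes\infty}.
\]
This proves sufficiency.

For necessity, let $X=\bigotimes_{i\in I}A_{n_i}$, and let $E(X)\subset B(L^2(X,\tau))$ be the $C^*$-algebra generated by left and right multiplications. As $\tau$ is unique, $E(X)$ and its ideal of compact operators are invariants of $X$. If $I$ is infinite, generators taken from distant summands give unitaries which tend weakly to $0$ and asymptotically commute with $E(X)$. So $E(X)$ contains no nonzero compact operator.

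Suppose that $I$ is finite. By Akemann and Ostrand \cite{AO}, $E(A_n)$ contains $\K$, with simple quotient $A_n\otimes A_n$. This extension is semisplit \cite[Section 15.1]{BO}, so $E(A_n)$ is exact. Thus $E(X)=\bigotimes_iE(A_{n_i})$ contains $\K$, and each of its ideals is a sum of products of ideals \cite[Corollary 9.4.6]{BO}. It follows that $E(X)/\K$ has exactly one minimal nonzero ideal for each $i\in I$, and that this ideal is stably isomorphic to $A_{n_i}\otimes A_{n_i}$. Its $K_1$-group is free of rank $2n_i$. So $X$ determines the family $(n_i)$ up to order.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C. A. Akemann and P. A. Ostrand, \emph{On a tensor product $C^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan 27 (1975).

\bibitem{AGKEP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, \emph{Strict comparison in reduced group $C^*$-algebras}, Invent. Math. (2025).

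\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Bu} A. Buchholz, \emph{Norm of convolution by operator-valued functions on free groups}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{CGSTW} J. R. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{CS} E. Christensen and A. M. Sinclair, \emph{Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. 71 (1995).

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem{Cu} J. Cuntz, \emph{K-theoretic amenability for discrete groups}, J. Reine Angew. Math. 344 (1983).

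\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in KK-theory}, K-Theory 23 (2001).

\bibitem{El} G. A. Elliott, \emph{An invariant for simple $C^*$-algebras}, Canadian Mathematical Society 1945--1995, Vol. 3, 1996.

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.

\bibitem{Ep} D. B. A. Epstein et al., \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{Ga} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. 761 (2020).

\bibitem{GKE} D. Gao and S. Kunnawalkam Elayavalli, \emph{Non-isomorphism of reduced free group $C^*$-algebras}, arXiv:2602.09995.

\bibitem{HM} U. Haagerup and M. Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. 250 (2007).

\bibitem{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

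\bibitem{HK} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem{Ki} E. Kirchberg, \emph{Commutants of unitaries in UHF algebras and functorial properties of exactness}, J. Reine Angew. Math. 452 (1994).

\bibitem{KES} S. Kunnawalkam Elayavalli and C. Schafhauser, \emph{Negative resolution to the $C^*$-algebraic Tarski problem}, arXiv:2503.10505.

\bibitem{LPP} F. Lust-Piquard and G. Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991).

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).

\bibitem{MR} T. Mei and \'E. Ricard, \emph{Free Hilbert transforms}, Duke Math. J. 166 (2017).

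\bibitem{Na} N. Nawata, \emph{Tensor products of the Razak--Jacelon algebra and reduced free group $C^*$-algebras}, arXiv:2612.03081.

\bibitem{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, github.com/openai/math.

\bibitem{Oz08} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem{Oz10} N. Ozawa, \emph{A comment on free group factors}, Banach Center Publ. 89 (2010).

\bibitem{Oz25} N. Ozawa, \emph{Proximality and selflessness for group $C^*$-algebras}, preprint, 2025.

\bibitem{PV} M. Pimsner and D. Voiculescu, \emph{K-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982).

\bibitem{Pi95} G. Pisier, \emph{Projections from a von Neumann algebra onto a subalgebra}, Bull. Soc. Math. France 123 (1995).

\bibitem{Pi22} G. Pisier, \emph{On the lifting property for $C^*$-algebras}, J. Noncommut. Geom. 16 (2022).

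\bibitem{Ro12} L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. 231 (2012).

\bibitem{Ro25} L. Robert, \emph{Selfless $C^*$-algebras}, Adv. Math. (2025).

\bibitem{Ror} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Sc1} C. Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. 759 (2020).

\bibitem{Sc2} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020).

\bibitem{Sh} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.

\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en K-th\'eorie (d'apr\`es J. Cuntz)}, K-Theory 1 (1988).

\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, K-Theory 17 (1999).

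\end{thebibliography}

\end{document}
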